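\documentclass[reqno,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\std}{\mathrm{std}}
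\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\disc}{\mathrm{disc}}

\begin{document}
\title[Twisted spinor $L$-series of genus at most $6$]{Holomorphy and the functional equation for twisted spinor $L$-series of genus at most $6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a cuspidal Siegel eigenform for the full modular group of genus $n \le 6$. We show that every twist of its spinor $L$-series by a non-trivial primitive Dirichlet character is entire and satisfies the predicted functional equation. The same holds for twists by non-trivial irreducible Artin representations with nilpotent or metabelian image. Both statements follow from a theorem over towers of cyclic extensions of $\QQ$. Its proof rests on a cyclic base change for similitude groups and on the poles of Eisenstein series for exceptional groups.
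\end{abstract}

\maketitle

\section{Introduction}

This paper establishes holomorphy and the functional equation for abelian and certain non-abelian twists of the spinor $L$-series of Siegel cusp forms of genus $n \le 6$.

The spinor $L$-series $Z_f$ of an eigenform $f$ of genus $n$ is an Euler product of degree $2^n$. Andrianov conjectured its continuation and functional equation, and proved them for $n = 2$ \cite{An}. Functoriality predicts more, namely that $Z_f$ belongs to an automorphic representation of $\GL_{2^n}$. Its twists should therefore satisfy functional equations too, and in level one the non-trivial Dirichlet twists should have no poles.

For $n = 2$, Krieg and Raum \cite{KR} obtained the functional equation of all primitive Dirichlet twists, and Pitale, Saha and Schmidt \cite{PSS} the transfer to $\GL_4$. For $n = 3$, the meromorphic continuation is due to Asgari and Schmidt \cite{AS}. Pollack \cite{Po} proved the functional equation under a hypothesis on Fourier coefficients, and Chenevier and Gan \cite{CG} constructed the transfer to $\GL_8$. In higher genus there are results for lifts, see for example \cite{Mu}. The integrals of Bump and Ginzburg \cite{BG} for $n \le 5$ need a Whittaker model, which holomorphic forms do not have. Kret and Shin \cite{KS} obtain meromorphic continuation in every genus, assuming a Steinberg component and a spin-regular weight. The first assumption excludes level one, and the second excludes all scalar weights once $n \ge 4$.

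We call a number field a \emph{cyclic tower} if it is obtained from $\QQ$ by finitely many successive cyclic extensions. It need not be Galois or totally real. Following \cite{AC}, an Artin representation of $\Gal(\overline\QQ/\QQ)$ is \emph{accessible} if it is an integral linear combination of representations induced from finite order characters of cyclic towers. The completed twisted spinor $L$-series $\ZZ_f^\tau$ and the explicit sign $\epsilon_f$ are given in Definition~\ref{def:spinor}. We say that $f$ is of \emph{general type} if its transfer to $\GL_{2n+1}$ is cuspidal.

\begin{theorem}[Main Theorem]
Let $2 \le n \le 6$, let $f \neq 0$ be a cuspidal Siegel eigenform of weight $k$ for $\Sp_{2n}(\ZZ)$, and put $w = nk - n(n+1)/2$. Let $\tau$ be an accessible Artin representation with root number $W(\tau)$.
\begin{itemize}
\item[(i)] The function $\ZZ_f^\tau$ has a meromorphic continuation to $\CC$, and
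\[
 \ZZ_f^\tau(s) = \epsilon_f^{\dim\tau}\, W(\tau)^{2^n}\, \ZZ_f^{\overline\tau}(w + 1 - s).
\]
\item[(ii)] If $\tau$ is induced from a non-trivial character of a cyclic tower, then $\ZZ_f^\tau$ is entire. This covers every primitive Dirichlet character $\chi \ne 1$, and every irreducible $\tau \neq 1$ with nilpotent or metabelian image.
\item[(iii)] The untwisted function $\ZZ_f^1$ has finitely many poles. It is entire if $f$ is of general type and $n \ne 3$.
\end{itemize}
The same holds for vector-valued $f$ of weight $k_1 \ge \dots \ge k_n > n$, with $w = \sum_i (k_i - i)$.
\end{theorem}

For a primitive character $\chi$ of conductor $N$ and Gau\ss\ sum $G_\chi$, one has $W(\chi)^{2^n} = G_\chi^{2^n}/N^{2^{n-1}}$. For $n = 2$ one has $\epsilon_f = (-1)^k$, so (i) contains the main theorem of \cite{KR}. The new cases are $n = 4, 5, 6$. Theorem~\ref{thm:tower} gives a version for all Hecke characters of cyclic towers. We do not reach arbitrary Artin twists, and in genus $n \ge 7$ we only treat certain lifts.

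The argument is arranged as follows. Section~\ref{sec:parameters} recalls the parameters of $f$ and draws some consequences from its Galois representation. In Section~\ref{sec:generic} we pass to generic representations and prove a cyclic base change theorem for similitude groups of any rank. Section~\ref{sec:eisenstein} shows that a pole of one of the relevant Langlands--Shahidi $L$-functions forces a Frobenius eigenvalue at almost every place. In Section~\ref{sec:general} we realize the spin parameter of a form of general type, at all places of a cyclic tower, on an orthogonal similitude group. Section~\ref{sec:decomposition} decomposes the spin parameter of an arbitrary eigenform. The proof is concluded in Section~\ref{sec:spinor}, where the Galois representation excludes the forced eigenvalues.

Several ideas are borrowed. The half-spin $L$-functions appear in Shahidi's list \cite{Sh88}. The passage from $\PGSp_{2n}$ to $\PGSO_{2n+2}$ by Xu's packets and a theta lift was used for $n = 3$ in \cite{CG}. Excluding poles by local non-unitarity is a method of Kim and Shahidi \cite{KiS, Ki00}. The base change argument is modelled on Labesse's \cite{La}, with a cuspidality condition in place of local hypotheses. The cited results of \cite{Ar, MW16, Xu18, Xu21} depend on \cite{AGIKMS} and on the twisted weighted fundamental lemma, whose proof is completed in \cite{HD}.

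\section{Siegel eigenforms and their parameters}
\label{sec:parameters}

A \emph{system} $X$ over a number field $K$ is a family of semisimple complex representations $X_v$ of the local Weil groups, all of one dimension and almost all unramified. We write $L(s,X)$ for its Euler product over the finite places and $\Lambda(s,X)$ for the product over all places. We use the usual factors $\epsilon(s,X)$ and $\gamma(s,X_v)$, the latter for the standard additive character. We say that $X$ \emph{satisfies the functional equation} if both sides of
\[
 \Lambda(s,X) = \epsilon(s,X)\,\Lambda(1-s,X^\vee)
\]
continue meromorphically and agree. This property is preserved by sums, differences, induction and the shifts $X(b) := X \otimes |\cdot|^b$. Restriction to an extension $K$ is written $X_K$. Automorphic representations of $\GL_r$ are identified with their systems of local parameters.

The \emph{exponents} of a system over $\QQ$ are the numbers $a$ in the characters $z^a \bar z^{a'}$ of $\CC^\times$ that occur in $X_\infty$. Let $I(a)$ be the representation of $W_\RR$ induced from $(z/|z|)^{2a}$, where $2a \in \ZZ_{\ge 0}$. Its $L$-factor is $\Gamma_\CC(s+a)$, where $\Gamma_\CC(s) = 2(2\pi)^{-s}\Gamma(s)$, and its $\epsilon$-factor is $i^{2a+1}$. Note that $I(a) \otimes \sgn \cong I(a)$.

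Let $f$ be a cuspidal eigenform for $\Sp_{2n}(\ZZ)$ of weight $k_1 \ge \dots \ge k_n > n$. There are no scalar cusp forms of level one and weight at most $6$ \cite{DI}, so this includes all scalar weights if $n \le 6$. Put $w_i = k_i - i$, $w = \sum_i w_i$ and $w_J = \sum_{i \in J} w_i$. Since $-1 \in \Sp_{2n}(\ZZ)$, the sum of the $k_i$ is even. Hence $w$ is odd for $n = 1,2,5,6$.

Let $c_p \in \Spin_{2n+1}(\CC)$ be the Satake parameters of the representation of $\PGSp_{2n}(\A)$ attached to $f$. For a place $v \mid p$ of a number field with norm $q_v = p^e$, put $c_v = c_p^e$. The \emph{spin parameter} $S_f$ is the self-dual system that is unramified at every $p$, with Frobenius $\spin(c_p)$, and has
\[
 S_{f,\infty} = \bigoplus_{J \subseteq \{2,\dots,n\}} I\big(|w/2 - w_J|\big).
\]
This is the composite of $\spin$ with the discrete series parameter of $f$, compare \cite{Sc}.

\begin{definition}
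\label{def:spinor}
For an Artin representation $\tau$ of conductor $N$, set $Z_f^\tau(s) := L(s - w/2, S_f \otimes \tau)$ and
\[
 \ZZ_f^\tau(s) := N^{2^{n-1}s} \prod_{J} \Gamma_\CC\big(s - \min(w_J, w - w_J)\big)^{\dim\tau}\, Z_f^\tau(s),
 \qquad
 \epsilon_f := \prod_J i^{\,|w - 2w_J| + 1},
\]
where $J$ runs through the subsets of $\{2,\dots,n\}$.
\end{definition}

We use Arthur's classification \cite{Ar} in the level one form given in \cite[Chapter 8]{CL}. There are self-dual cuspidal representations $\pi_0,\dots,\pi_t$ of groups $\PGL_{r_i}(\A)$, unramified at all primes, and integers $d_i \ge 1$, such that the system
\begin{equation}
\label{eq:arthur}
 \bigoplus_{i=0}^t \Big( \pi_i\big(\tfrac{d_i-1}{2}\big) \oplus \pi_i\big(\tfrac{d_i-3}{2}\big) \oplus \dots \oplus \pi_i\big(\tfrac{1-d_i}{2}\big) \Big)
\end{equation}
has Frobenius $\std(c_p)$ at every $p$ and exponents $0, \pm w_1, \dots, \pm w_n$. Each $\pi_i$ is tempered at all places. It is orthogonal if $d_i$ is odd, and symplectic otherwise. We have $d_0 = 1$, and $r_0 = 2n_0 + 1$ is odd. For $i > 0$ the number $r_i$ is even, and it is divisible by $4$ if $d_i$ is odd. General type means $t = 0$. If $n_0 \ge 1$, the multiplicity formula provides an eigenform $f_0$ of genus $n_0$ and of general type, with all weights greater than $n_0$, whose transfer is $\pi_0$.

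Let $X$ be a system over $\QQ$, unramified at all primes, with exponents in $b + \ZZ$ for some $b \in \frac12\ZZ$. We call $X$ \emph{Galois} if, for every prime $\ell$ and isomorphism $\CC \cong \overline\QQ_\ell$, there is an $\ell$-adic representation of $\Gal(\overline\QQ/\QQ)$ that is unramified outside $\ell$ and has the Frobenius eigenvalues of $X(b)$ at every $p \neq \ell$. We need two facts.
\begin{itemize}
\item[(G1)] There is a semisimple $\rho_f \colon \Gal(\overline\QQ/\QQ) \to \GSpin_{2n+1}(\overline\QQ_\ell)$, unramified outside $\ell$ and crystalline at $\ell$, such that $\rho_f(\Frob_p)^{\mathrm{ss}}$ is conjugate to $p^{w/2}c_p$ for all $p \neq \ell$ \cite[Theorem 2]{Ta}. In particular, $S_f$ is Galois.
\item[(G2)] A self-dual cuspidal representation of $\PGL_r(\A)$, unramified at all primes, is Galois if its exponents are distinct and lie in one class of $\frac12\ZZ/\ZZ$. If $4 \mid r$, the exponent $0$ may occur twice. See \cite[Section 8.2]{CL} and the references there.
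\end{itemize}
We also use the following form of Chebotarev's theorem \cite{Se}. In the Zariski closure of the image of an $\ell$-adic representation, take a closed, conjugation invariant subset containing no connected component. Then it contains the Frobenius elements of a set of places of density zero only.

\begin{lemma}
\label{la:density}
Let $R$ be a representation of $\Spin_{2n+1}$, let $b \in \frac12\ZZ$, and let $\zeta \ne 1$ be a root of unity. In any number field $K$, the places $v$ for which $\zeta q_v^b$ is an eigenvalue of $R(c_v)$ have density zero. If $w$ is odd, this also holds for $R = \spin$, $b = 0$, $\zeta = 1$.
\end{lemma}

\begin{proof}
Let $\nu$ be the $\ell$-adic character with $\nu(\Frob_p) = p$, and let $\mathcal G$ be the Zariski closure of the image of $(\rho_f,\nu)$. A representation of $\mathcal G/\mathcal G^0$ gives a crystalline Galois representation with finite image. It is thus unramified at $\ell$, hence at all primes, hence trivial. So $\mathcal G$ is connected, and the image of $\Gal(\overline\QQ/K)$ is Zariski dense in it.

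We may take $R$ irreducible and extend it to $\GSpin_{2n+1}$, the centre acting by $z^e$ with $e \in \{0,1\}$. Put $b' = b + ew/2$. If $b' \in \ZZ$, the function $\det(R - \zeta\nu^{b'})$ on $\mathcal G$ does not vanish at the identity. If $b' \notin \ZZ$, consider $\det(R^2 - \zeta^2\nu^{2b'})$. It does not vanish identically on the Hodge--Tate cocharacter, because $R^2$ has even weights there and $\nu^{2b'}$ has odd weight. This second case allows $\zeta = 1$. Chebotarev's theorem finishes the proof.
\end{proof}

\begin{corollary}
\label{cor:cuspidal}
Let $A$ be a cuspidal representation of $\GL_r(\A)$. Suppose that for some $R$ and almost all $p$, every ratio of two Frobenius eigenvalues of $A_p$ is an eigenvalue of $R(c_p)$. Then $A_K$ is cuspidal automorphic for every cyclic tower $K$. In particular, this holds for $A = \pi_i$.
\end{corollary}

\begin{proof}
Apply the base change of \cite{AC} in steps of prime degree. If cuspidality is lost in a step above $F$, then $A_F \cong A_F \otimes \eta$ for a character $\eta \neq 1$ of finite order. So $\eta(\Frob_v)$ is an eigenvalue of $R(c_v)$ for almost all $v$, contrary to Lemma~\ref{la:density}. For $\pi_i$ take $R = \std \otimes \std$.
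\end{proof}

\begin{lemma}
\label{la:signs}
Let $X$ and $Y$ be Galois systems with the same exponents. Suppose that at every prime their Frobenius classes agree up to sign. Then $X_p \cong Y_p$ for every prime $p$.
\end{lemma}

\begin{proof}
Let $\mathcal G_\ell$ be the Zariski closure of the joint image of the two $\ell$-adic representations. Its component group cuts out a number field $E_\ell$ unramified outside $\ell$. Let $Z^\pm$ be the closed set of $(x,y) \in \mathcal G_\ell$ such that $x$ and $\pm y$ have the same characteristic polynomial. Every component lies in $Z^+$ or in $Z^-$. The identity is not in $Z^-$, so $\mathcal G_\ell^0 \subseteq Z^+$. Hence $X_p \cong Y_p$ whenever $p \ne \ell$ splits completely in $E_\ell$.

Suppose that a component $C$ is not contained in $Z^+$. Then $X_p \not\cong Y_p$ for the primes whose Frobenius class meets $C$, apart from a set of density zero. For $\ell' \neq \ell$ we have $E_\ell \cap E_{\ell'} = \QQ$, so a positive proportion of these primes splits completely in $E_{\ell'}$. This is a contradiction. Thus $\mathcal G_\ell = Z^+$ for every $\ell$.
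\end{proof}

\section{Generic forms and base change for similitude groups}
\label{sec:generic}

In this section $F$ is a number field, and $G$ is $\GSp_{2n}$ or the split group $\GSO_{2n}$, with $n \ge 2$ in the second case. Let $G^1$ be its derived group. The \emph{transfer} of a discrete automorphic representation of $G(\A_F)$ is Arthur's transfer of its restriction to $G^1$. \emph{Generic} always means globally generic. For $\GSO_{2n}$, local components and their parameters are compared up to the outer automorphism. This affects neither $\std$ nor $\spin^+ \oplus \spin^-$.

\begin{lemma}
\label{la:generic}
Let $\pi$ be a discrete automorphic representation of $G(\A_F)$ with trivial central character, whose transfer is a sum of distinct unitary cuspidal representations. There is a generic cuspidal $\pi'$ with trivial central character that agrees with $\pi$ at almost all places. Wherever $\pi_v$ is unramified and tempered, $\pi'_v$ is a constituent of the same principal series.
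\end{lemma}

\begin{proof}
Automorphic descent \cite{GRS11} gives a generic cuspidal representation of $G^1(\A_F)$ with the same transfer, and hence with trivial central character. Extend it to a generic cuspidal representation $\pi''$ of $G(\A_F)$ with trivial central character \cite[Lemma 5.3]{Xu18}. By \cite[Theorem 1.1]{Xu21}, the discrete representations with this transfer and central character lie in the twists of one global packet by quadratic Hecke characters of the similitude factor. So a twist $\pi'$ of $\pi''$ lies in the packet of $\pi$. The last assertion holds because the local packets of \cite{Xu18} are compatible with parabolic induction.
\end{proof}

The next statement summarizes the theta correspondence that we need. Non-vanishing, cuspidality and genericity are proved in \cite{GRS97}. For the extension to similitudes and the local parameters, see \cite{Ro, Ku} and \cite{CG}.

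\begin{lemma}
\label{la:theta}
Let $\pi$ be a generic cuspidal representation of $\PGSp_{2n}(\A_F)$ with transfer $\Pi$. Put $m = 2n$ if $\Pi$ has the trivial character as a summand, and $m = 2n+2$ otherwise. Then the theta lift of $\pi$ to $\PGSO_m(\A_F)$ is cuspidal and has a generic constituent $\sigma$. Wherever $\pi_v$ is unramified, $\sigma_v$ belongs to an unramified principal series. The two parameters correspond under $\Spin_{2n} \subset \Spin_{2n+1} \subset \Spin_{2n+2}$.
\end{lemma}

Base change of the transfer determines the spin parameters only up to one sign at each place. The following proposition fixes almost all of these signs.

\begin{proposition}
\label{prop:basechange}
Let $K/F$ be cyclic of prime degree $l$. Let $\pi$ be a discrete automorphic representation of $G(\A_F)$ with trivial central character and transfer $\Pi$. Assume that $\Pi_K$ is cuspidal. Then there is a discrete automorphic representation of $G(\A_K)$ with trivial central character whose parameters are, at almost all places, the restrictions of those of $\pi$.
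\end{proposition}

\begin{proof}
Let $R = \mathrm{Res}_{K/F}G$, and let $\theta$ generate $\Gal(K/F)$. Fix a sufficiently large finite set $V$ of places of $F$. Let $c$ be the family of Satake parameters outside $V$, and $\lambda$ the infinitesimal character, that $\pi$ defines for $R$ by restriction of parameters. The stable twisted trace formula \cite[X.8.1]{MW16} gives
\begin{equation}
\label{eq:trace}
 I^{R\theta}_{\disc,\lambda,c}(\varphi) = \sum_{G'} \iota(G') \sum_{(\lambda',c') \mapsto (\lambda,c)} S^{G'}_{\disc,\lambda',c'}(\varphi^{G'})
\end{equation}
for test functions $\varphi$ at $V$, with constants $\iota(G') > 0$. For base change, $G'$ runs through the elliptic endoscopic groups of $G$. The group $G$ itself occurs once, since the centre of its dual group is connected. Its transfer factor is $1$.

Consider a family $c'$ for $G$ that comes from an automorphic representation of a proper Levi subgroup or of a proper iterated endoscopic group. Up to the similitude factor, these groups are products of general linear and quasi-split classical groups \cite[Section 2]{Xu18}. By \cite{Ar}, $\std(c')$ then belongs to an isobaric sum with at least two terms, and so does its base change. As $\Pi_K$ is cuspidal, strong multiplicity one shows that $c'$ does not map to $c$. For the same reason, $c$ does not come from a proper Levi subgroup of $R$.

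By its inductive definition, $S^{G'}_\disc$ only involves families that come from automorphic representations of $G'$ and of its iterated endoscopic groups. So only $G' = G$ contributes to \eqref{eq:trace}. Moreover, $S^G_{\disc,\lambda',c'}$ equals $I^G_{\disc,\lambda',c'}$ and contains no terms from proper Levi subgroups. The right hand side of \eqref{eq:trace} is therefore $\iota(G)\,\Theta(\varphi^G)$, where
\[
 \Theta = \sum_{\pi'} m(\pi')\, \mathrm{tr}\, \pi'_V
\]
is a stable distribution. The sum is over the discrete representations whose parameters map to $(\lambda,c)$, and it includes $\pi$.

This sum is finite. Indeed, the central character of $\pi'$ is a character of $\Gal(K/F)$, and the transfer of $\pi'$ is a twist of $\Pi$ by such a character. This leaves finitely many choices for $\pi'_V$, and the level outside $V$ is fixed.

The distribution $\Theta$ vanishes on no neighbourhood of the identity, since it is positive on suitable functions $h * h^*$ of arbitrarily small support. So the character $\Theta$ is non-zero at some strongly regular $\gamma \in G(F_V)$ close to the identity. Write $\gamma = \delta^l$ with $\delta$ in the centralizer of $\gamma$. Then $\gamma$ is a norm of $\delta\theta$. Take $\varphi \ge 0$ non-zero at $\delta\theta$ and supported close to it. The stable orbital integrals of $\varphi^G$ are non-negative, non-zero at $\gamma$, and supported close to the stable class of $\gamma$. The Weyl integration formula gives $\Theta(\varphi^G) \neq 0$. By continuity, we may then replace $\varphi$ by a function that is finite under a maximal compact subgroup.

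Thus the left hand side of \eqref{eq:trace} is non-zero, and $c$ comes from the discrete spectrum of a Levi subgroup of $R$. We saw that this Levi subgroup must be $R$. The central character is trivial at almost all places, hence trivial.
\end{proof}

\section{Eisenstein series and their poles}
\label{sec:eisenstein}

Let $H$ be a split, simply connected group over a number field $K$. Let $P$ be a maximal parabolic subgroup with Levi factor $M$, and let $\varpi$ be the associated fundamental weight, viewed as a character of $M$. The dual group of $M_{\mathrm{ad}}$ acts on the graded pieces $R_1, R_2$ of the dual nilradical. We need the following cases of \cite{Sh88}. An outer automorphism of $M_{\mathrm{ad}}$ exchanges the two half-spin representations, so either may be used.
\[
\begin{array}{c|cccccc}
 H & E_6 & E_7 & E_8 & E_7 & D_6 & E_6 \\ \hline
 M_{\mathrm{ad}} & \PGSO_{10} & \PGSO_{12} & \PGSO_{14} & \PGSO_{10} \times \PGL_2 & \PGL_6 & \PGL_6 \\
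 R_1 & \spin^\pm & \spin^\pm & \spin^\pm & \spin^\pm \otimes \std & \wedge^2 & \wedge^3 \\
 R_2 & 0 & 1 & \std & \std \otimes 1 & 0 & 1
\end{array}
\]
Let $\sigma$ be a generic cuspidal representation of $M_{\mathrm{ad}}(\A_K)$. Assume that it is tempered everywhere and belongs to a principal series at each finite place. Let $\phi_v$ be its parameters, and put $X_j = (R_j \circ \phi_v)_v$.

\begin{proposition}
\label{prop:poles}
Let $\chi$ be a unitary Hecke character of $K$.
\begin{itemize}
\item[(i)] The system $X_1 \otimes \chi$ satisfies the functional equation.
\item[(ii)] Assume that $X_2$ is zero, or a sum of unitary cuspidal representations one of which is the trivial character. Then $\Lambda(s, X_1 \otimes \chi)$ has finitely many poles, and none in the first case of the table.
\item[(iii)] Under the same assumption, let $s_0$ be a pole with $\mathrm{Re}\, s_0 \ge \frac12$. Then $\chi_0 = \chi\,|\cdot|^{i\,\mathrm{Im}\,s_0}$ has finite order. For almost every $v$, either $1$ is a Frobenius eigenvalue of $(X_1 \otimes \chi_0)_v$, or $\chi_0^2 \neq 1$ and $1$ is a Frobenius eigenvalue of $(X_2 \otimes \chi_0^2)_v$.
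\end{itemize}
\end{proposition}

\begin{proof}
Take a generic constituent of the pullback of $\sigma$ to $M$, and let $\sigma'$ be its twist by $\chi \circ \varpi$. Part (i) is \cite[Theorem 7.7]{Sh90} for $\sigma'$. Shahidi's $\gamma$-factors are those of $X_1 \otimes \chi$ at archimedean places and for principal series \cite[Theorem 3.5]{Sh90}. By temperedness, they determine the $L$- and $\epsilon$-factors.

Let $\mathcal I(s)$ be induced from $\sigma' \otimes |\varpi|^s$. On a pure tensor that is spherical outside a large finite set $V$, the global intertwining operator is
\[
 \mathcal M(s) = \prod_{j=1}^2 \frac{L^V(js, X_j \otimes \chi^j)}{L^V(1+js, X_j \otimes \chi^j)} \; \bigotimes_{v \in V} \mathcal M_v(s).
\]
Suppose that $\mathrm{Re}\, s \ge \frac12$. By temperedness, the operators $\mathcal M_v(s)$, the local $L$-factors and the denominators are holomorphic and non-zero. The function $L^V(2s, X_2 \otimes \chi^2)$ has no zero there, by the theorem of Jacquet and Shalika. Hence a pole $s_0$ of $\Lambda(s, X_1 \otimes \chi)$ in this half plane is a pole of $\mathcal M(s)$.

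We recall the properties of such poles from \cite[IV.3]{MW95}. They are simple and finite in number. They occur only if $P$ is self-associate, which fails in the first case of the table. Together with (i) and the same argument for the contragredient, this proves (ii). Now replace $\chi$ by $\chi_0$, so that $s_0$ is real. Then $\sigma'$ is fixed by the non-trivial element of the relative Weyl group, and the residues of the Eisenstein series are square integrable. In particular, the Langlands quotient of each $\mathcal I_v(s_0)$ is unitary. The Weyl element inverts the connected centre of $M$, on which $\sigma'$ acts by a positive power of $\chi$. So $\chi$ has finite order.

Let $v \notin V$. We claim that $\mathcal I_v(s)$ is reducible for some real $s \ge s_0$. Otherwise the operators $\mathcal M_v(s)$ define a continuous family of non-degenerate invariant Hermitian forms for $s \ge s_0$. The form is definite at $s_0$, and therefore for all $s \ge s_0$. This is impossible, because the matrix coefficients of $\mathcal I_v(s)$ are unbounded for large $s$.

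By the standard module theorem \cite{CS, HM}, $\mathcal I_v(s)$ is reducible at a point $s > 0$ only if one of the local factors $L\big(1 - js, (X_j \otimes \chi^j)_v^\vee\big)$ has a pole. By temperedness, this means that $s = 1/j$ and that $1$ is a Frobenius eigenvalue of $(X_j \otimes \chi^j)_v$. If $j = 2$, then $s_0 = \frac12$ and $X_2 \neq 0$. In that case $\chi^2 \neq 1$, for otherwise $L^V(2s, X_2)$ would make the pole of $\mathcal M(s)$ at least double.
\end{proof}

\section{Eigenforms of general type}
\label{sec:general}

Along with the forms of general type, we treat the forms of genus $6$ with $r_1 = 12$. Their transfer is $1 \oplus \pi_1$.

\begin{proposition}
\label{prop:general}
Let $n \le 6$, and let $K$ be a cyclic tower, with $K = \QQ$ if $n \le 3$. In each of the following cases there is a generic cuspidal representation $\sigma$ of $\PGSO_m(\A_K)$ whose parameters $\phi$ are as stated at all places. It is tempered everywhere and belongs to a principal series at each finite place.
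\begin{itemize}
\item[(i)] If $f$ is of general type, then $m = 2n+2$, $\std \circ \phi = (\pi_0 \oplus 1)_K$ and $\spin^\pm \circ \phi = (S_f)_K$.
\item[(ii)] If $n = 6$ and $r_1 = 12$, then $m = 12$, $\std \circ \phi = (\pi_1)_K$ and $(\spin^+ \oplus \spin^-) \circ \phi = (S_f)_K$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $S = S_f$. By Corollary~\ref{cor:cuspidal}, we can apply Proposition~\ref{prop:basechange} along the tower. In case (i), do so on $\GSp_{2n}$, and then use Lemmas~\ref{la:generic} and~\ref{la:theta}. In case (ii), first use these two lemmas over $\QQ$, then base change on $\GSO_{12}$, and use Lemma~\ref{la:generic} again. We obtain a generic cuspidal $\sigma$ with the required parameters at almost all places. If $K = \QQ$, it has them at all primes.

The transfer of $\sigma$ is thus $(\pi_0 \oplus 1)_K$ or $(\pi_1)_K$. By \cite{Ar}, the restriction of each $\sigma_u$ to $\SO_m$ lies in the corresponding tempered packet, whose parameter is unramified if $u$ is finite. Hence $\sigma_u$ is tempered, it belongs to a principal series if $u$ is finite, and $\std \circ \phi_u$ is as stated. Two lifts of a parameter from $\SO_m$ to $\Spin_m$ differ by a quadratic character. So the system $Y = \spin^\pm \circ \phi$ in case (i), or $Y = (\spin^+ \oplus \spin^-) \circ \phi$ in case (ii), satisfies
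\[
 Y_u \cong S_u \otimes \omega_u, \qquad \omega_u^2 = 1,
\]
with $\omega_u = 1$ for almost all $u$. At an archimedean place we get $Y_u \cong S_u$, since $S_\infty \otimes \sgn \cong S_\infty$. This settles $K = \QQ$.

We proceed by induction along the tower. Let $K/F$ be cyclic of prime degree, and assume the proposition for $F$. Let $\chi$ be a unitary Hecke character of $F$. By Proposition~\ref{prop:poles}(i), the system $Y \otimes \chi_K$ satisfies the functional equation. So does $S_K \otimes \chi_K$, because its induction to $F$ is the sum of the $S_F \otimes \chi\eta$ over the characters $\eta$ of $\Gal(K/F)$. Dividing the two equations gives
\begin{equation}
\label{eq:gamma}
 \prod_{v \in V} \prod_{u \mid v} \frac{\gamma(s, S_u \otimes \omega_u\chi_u)}{\gamma(s, S_u \otimes \chi_u)} = 1.
\end{equation}
Here $V$ is the finite set of places of $F$ below the finite places $u$ with $\omega_u \neq 1$.

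Fix $v \in V$. Choose $\chi$ trivial at $v$, and so ramified at the other places of $V$ that $\chi_u$ and $\omega_u\chi_u$ are ramified above them. These other places contribute neither zeros nor poles to \eqref{eq:gamma}. The $\gamma$-factors above $v$ have their poles on $\mathrm{Re}\, s = 1$, and their zeros on $\mathrm{Re}\, s = 0$ at the poles of the $L$-factors. Therefore
\[
 \prod_{u \mid v} L(s, S_u \otimes \omega_u) = \prod_{u \mid v} L(s, S_u).
\]
Comparing degrees shows that every $\omega_u$ is unramified. All $S_u$ with $u \mid v$ have the same multiset of Frobenius eigenvalues. If some $\omega_u$ is non-trivial, the identity says that this multiset equals its negative. In either case $Y_u \cong S_u$.
\end{proof}

\section{A decomposition of the spin parameter}
\label{sec:decomposition}

Let $f$ be any eigenform of genus $n \le 6$ as in Section~\ref{sec:parameters}. We call the following systems \emph{basic}:
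\begin{itemize}
\item[(a)] $A \otimes B$, where $A$ and $B$ are tempered cuspidal representations of $\PGL_r(\A)$ and $\PGL_{r'}(\A)$, unramified at all primes, with $r, r' \ge 1$;
\item[(b)] $S_{f_0}$ if $n_0 \ge 4$, and $S_{f_0} \otimes B$ if $n_0 = 4$, with $B$ as in (a) and $r' = 2$;
\item[(c)] $S_f$ if $r_1 = 12$;
\item[(d)] $\wedge^2\pi_1$ and $\wedge^3\pi_1$ if $r_1 = 6$.
\end{itemize}

\begin{proposition}
\label{prop:decomposition}
There is a finite sum $S' = \bigoplus_\mu X^\mu(b_\mu)$, with $X^\mu$ basic and $b_\mu \in \frac12\ZZ$, such that $S'_p \cong S_{f,p}$ for every prime $p$. Moreover,
\[
 \gamma(s, S'_u \otimes \chi_u) = \gamma(s, S_{f,u} \otimes \chi_u)
\]
for every archimedean place $u$ of a number field and every character $\chi_u$.
\end{proposition}

\begin{proof}
If $r_1 = 12$, take $S' = S_f$. We exclude this case from now on.

We first attach a Galois system $T_i$ to each $i$ with $d_i$ odd. At every place it will be the full spin representation of a lift of $\pi_i$ to $\Spin_{r_i}$. Put $T_0 = S_{f_0}$, or $T_0 = 1$ if $n_0 = 0$. For $i > 0$ we have $r_i \in \{4,8\}$. Descent gives a generic cuspidal representation of $\SO_{r_i}(\A)$ with transfer $\pi_i$. For the standard Whittaker datum it is spherical at all primes. Since $\A^\times = \QQ^\times \times \RR_{>0} \times \widehat\ZZ^\times$, it extends to a generic cuspidal representation of $\PGSO_{r_i}(\A)$ that is spherical at all primes. Let $T_i$ be the sum of its two half-spin systems.

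The half-spin systems of such a representation of $\PGSO_m(\A)$ are sums of cuspidal representations if $m \le 8$. For $m = 4, 6$ this follows from $\PGSO_4 \cong \PGL_2 \times \PGL_2$ and $\PGSO_6 \cong \PGL_4$. For $m = 8$, apply triality, pull back to $\SO_8$, and use the transfer of \cite{CKPSS}, which respects the unramified and archimedean parameters. Thus $T_i$ is a sum of cuspidal representations for $i > 0$. By Proposition~\ref{prop:general}, so is $T_0$ if $n_0 \le 3$. For $r_i = 4$ the summands are elliptic eigenforms. For $r_i = 8$, triality preserves the discrete series, so the summands satisfy the hypothesis of (G2). Together with (G1), this shows that every $T_i$ is Galois.

Next, to each term $\pi_i(j)$ of \eqref{eq:arthur} with $j > 0$, attach
\[
 U_{i,j} = \bigoplus_{e=0}^{r_i} (\wedge^e \pi_i)\big((e - r_i/2)j\big).
\]
This is the full spin representation of a lift of $\pi_i(j) \oplus \pi_i(-j)$, and it is Galois by (G2). Let $S'$ be the tensor product of all $T_i$ and all $U_{i,j}$. Spin modules multiply under orthogonal sums. Hence $S'_v = \spin \circ \phi'_v$ at every place, where $\phi'_v$ is a lift of \eqref{eq:arthur} to $\Spin_{2n+1}$. So $S'$ and $S_f$ have the same exponents, and their Frobenius classes agree up to sign. Lemma~\ref{la:signs} gives $S'_p \cong S_{f,p}$ for all $p$.

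We now expand $S'$. Say that a factor of dimension $2^h$ has rank $h$. The ranks add up to $n \le 6$, and all factors except $T_0$ have even rank. A factor of rank at most $2$ is a sum of shifts of the trivial character and of cuspidal representations of $\PGL_2$. There are three cases.
\begin{itemize}
\item If $n_0 \ge 4$, there is at most one further factor. It has rank $2$ and occurs only for $n_0 = 4$. We obtain summands of type (b).
\item If some $U_{i,j}$ has rank $6$, it is the only non-trivial factor. Since $\wedge^e\pi_1 \cong \wedge^{6-e}\pi_1$, we obtain summands of types (a) and (d).
\item Otherwise every factor is a sum of shifted cuspidal representations, by the above and by the exterior square transfer for $\GL_4$ \cite{Ki03}. There are at most three non-trivial factors. If there are three, they all have rank at most $2$, and we merge two of them by the tensor product transfer for $\GL_2 \times \GL_2$ \cite{Ra}. We obtain summands of type (a).
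\end{itemize}
The unitary cuspidal representations that occur have level one and real exponents, so their central characters are trivial.

It remains to compare the archimedean factors. All exponents lie in $w/2 + \ZZ$. At a complex place, the $\gamma$-factor of a sum of characters $z^a\bar z^{a'}\chi_u$ then depends only on the two multisets $\{a\}$ and $\{a'\}$, and these agree for $S'$ and $S_f$.

At a real place, give $|\cdot|^a\sgn^\delta$ the parity $(-1)^{a + \delta - w/2}$. Two characters of opposite parity and exponents $a \ge a'$ together have the same twisted $\gamma$-factors as $I(\frac{a-a'}{2})(\frac{a+a'}{2})$. This is the duplication formula. So the twisted $\gamma$-factors depend only on the exponents and on the sum of the parities of the one-dimensional constituents. For $S_{f,\infty}$ this sum is zero.

To compute it for $S'_\infty$, let $\mathbf j \in W_\RR \setminus \CC^\times$ satisfy $\mathbf j^2 = -1$. Write $\phi'_\infty(x) = |x|^\xi$ on $\RR_{>0} \subset W_\RR$, where $|\cdot|$ is the norm of $W_\RR$ and $\xi$ lies in the Lie algebra. Put $y = \phi'_\infty(\mathbf j)\exp(\pi i \xi)$. The sum in question is $e^{-\pi i w/2}\,\mathrm{tr}\,\spin(y)$. At infinity, \eqref{eq:arthur} contains a summand $I(a)(j)$ with $a + j \in \ZZ$, on which $y$ has the eigenvalues $1$ and $-1$. The spin character is $\prod_h (x_h^{1/2} + x_h^{-1/2})$ in terms of the eigenvalues $1, x_h^{\pm1}$ in $\std$. It therefore vanishes at $y$.
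\end{proof}

\section{The twisted spinor $L$-function}
\label{sec:spinor}

We can now prove the result over cyclic towers, from which the Main Theorem will follow.

\begin{theorem}
\label{thm:tower}
Let $f$ be a cuspidal eigenform for $\Sp_{2n}(\ZZ)$ with $n \le 6$ and $k_n > n$. Let $\chi$ be a unitary Hecke character of a cyclic tower $K$. Then $(S_f)_K \otimes \chi$ satisfies the functional equation, and $\Lambda(s, (S_f)_K \otimes \chi)$ has finitely many poles. It is entire if $\chi$ is not a power of $|\cdot|$. It is entire for all $\chi$ if $f$ is of general type and $n \neq 3$.
\end{theorem}

\begin{proof}
Let $X(b)$ be one of the summands in Proposition~\ref{prop:decomposition}. The representations $A$, $B$ and $\pi_i$ that enter $X$ stay cuspidal over $K$. This is Corollary~\ref{cor:cuspidal}, with $R = \spin \otimes \spin$ for $A$ and $B$.

In cases (b), (c) and (d), the system $X_K$ is a system $X_1$ of Section~\ref{sec:eisenstein}, or a sum of two of them. For (b) and (c), this is Proposition~\ref{prop:general}, applied to $f_0$ and to $f$. The accompanying system $X_2$ is $0$, $1$ or $(\pi_0 \oplus 1)_K$, so Proposition~\ref{prop:poles} applies. In case (a), its conclusions hold with $X_2 = 0$ by Rankin--Selberg theory \cite[Appendice]{MW89}. Indeed, a pole requires $A_K \otimes \chi_0 \cong B_K^\vee$, and the central characters then show that $\chi_0$ has finite order. Thus in all cases $X_K \otimes \chi$ satisfies the functional equation and has finitely many poles.

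Suppose that there is a pole and that $\chi$ is not a power of $|\cdot|$. In cases (b) to (d) the system $X$ is self-dual, so after inverting $\chi$ if necessary we may assume that the pole has real part at least $\frac12$. We obtain a character $\chi_0 \ne 1$ of finite order. Let $\zeta$ generate its image. The places with $\chi_0(\Frob_v) = \zeta$ have positive density. At almost all of them one of the following holds:
\begin{itemize}
\item $\zeta^{-1}q_v^{-b}$ is an eigenvalue of $\spin(c_v)$;
\item $\zeta^2 \neq 1$, and $\zeta^{-2}$ is an eigenvalue of $\std(c_v)$.
\end{itemize}
This contradicts Lemma~\ref{la:density}. Hence $\Lambda(s, X_K \otimes \chi)$ is entire unless $\chi$ is a power of $|\cdot|$.

Gamma factors have no zeros. So the product
\[
 L(s, (S_f)_K \otimes \chi) = \prod_\mu L(s + b_\mu, X^\mu_K \otimes \chi)
\]
has finitely many poles, and none unless $\chi$ is a power of $|\cdot|$. The systems $S'_K \otimes \chi$ and $(S_f)_K \otimes \chi$ have the same finite components and the same archimedean $\gamma$-factors. The functional equation of the former thus gives that of the latter. The archimedean $L$-factors of $(S_f)_K \otimes \chi$ are holomorphic for $\mathrm{Re}\, s > 0$. This proves the statements on poles in that half plane, and the functional equation extends them to $\CC$.

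Finally, let $f$ be of general type. Then $S_f$ itself is basic if $n \neq 3$. For $n = 4$ we are in the first case of the table, where there are no poles. For $n = 1,2,5,6$, a pole with $\chi_0 = 1$ would make $1$ an eigenvalue of almost all $\spin(c_v)$. Since $w$ is odd, the last part of Lemma~\ref{la:density} excludes this.
\end{proof}

The proof also works in any genus if $n_0 \le 3$, $t = 1$ and $r_1 = 2$, which includes all Ikeda lifts of weight greater than $n$. In this situation $S'$ is a sum of shifts of the systems $T_0 \otimes \mathrm{Sym}^e\pi_1$, and these are sums of systems of type (a) by \cite{NT}.

\begin{proof}[Proof of the Main Theorem]
Write $\tau = \sum_j m_j \Ind_{K_j}^\QQ \chi_j$ with cyclic towers $K_j$ and $m_j \in \ZZ$. Then $S_f \otimes \tau$ is the same combination of the systems induced from $(S_f)_{K_j} \otimes \chi_j$. By Theorem~\ref{thm:tower}, it satisfies the functional equation.

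We have $S_{f,\infty} \otimes \tau_\infty \cong S_{f,\infty}^{\oplus \dim\tau}$. Hence
\[
 \ZZ_f^\tau(s) = N^{2^{n-1}s}\,\Lambda(s - w/2, S_f \otimes \tau),
\]
and the $\epsilon$-factor at infinity is $\epsilon_f^{\dim\tau}$. At a prime $p$, the representation $S_{f,p}$ is unramified of dimension $2^n$ and determinant $1$. So the local $\epsilon$-factor is $\epsilon(s,\tau_p)^{2^n}$. The $\epsilon$-factor of $\tau_\infty$ is a fourth root of unity, and $n \ge 2$. Therefore
\[
 \epsilon(s, S_f \otimes \tau) = \epsilon_f^{\dim\tau}\, W(\tau)^{2^n} N^{2^n(1/2 - s)},
\]
which gives (i).

The statements on poles in (ii) and (iii) are those of Theorem~\ref{thm:tower}. Lastly, an irreducible representation $\tau \neq 1$ of a nilpotent or metabelian group is induced from a character of a subnormal subgroup. That character is non-trivial by Frobenius reciprocity, and the fixed field of the subgroup is a cyclic tower.
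\end{proof}

\end{document}
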